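\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ZT}{\mathbb{Z}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FR}{\mathrm{F}\mathbb{R}}
\newcommand{\LS}{\lesssim}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rq}{\operatorname{Re}\sqrt{q}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}
\title[$\ZT$ Harmonic 1-Forms and the Fixed Point Property]{The $\ZT$ Harmonic 1-Forms and the Fixed Point Property for Trees}
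\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed oriented manifolds of dimension at least five that carry a $\ZT$ harmonic 1-form for every Riemannian metric. They are exactly those whose fundamental group acts on an $\R$-tree without a fixed point. In dimension four, the same holds after connected sum with copies of $S^2\times S^2$. No regularity is assumed for the branch locus. As an application, a special Lagrangian submanifold of dimension at least five whose fundamental group has no such action can be made rigid in multiplicity two by changing the K\"ahler form.
\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be a closed special Lagrangian submanifold of a Calabi-Yau manifold. By McLean \cite{McL}, its small deformations correspond to harmonic 1-forms, so the first Betti number decides whether there are any. Donaldson \cite{Don} proposed, and He \cite{He} proved, that nondegenerate $\ZT$ harmonic 1-forms generate branched deformations of $2L$. Taubes \cite{Tau1,Tau2} had earlier found $\ZT$ harmonic 1-forms at the ends of the moduli spaces of flat $\mathrm{PSL}(2,\mathbb C)$ connections and of Kapustin-Witten solutions.

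We use Taubes' general definition. A \emph{$\ZT$ harmonic 1-form} on a closed Riemannian manifold $M$ consists of a closed set $Z$, a flat Euclidean line bundle $\mathcal I$ over $M\setminus Z$, and a nonzero $\mathcal I$ valued 1-form $\alpha$ with $d\alpha=d\star\alpha=0$. We require that $\na\alpha\in L^2$ and that $|\alpha|$ extends by zero to a H\"older continuous function on $M$. The set $Z$ may be singular or empty, and $\mathcal I$ may be trivial.

Since $Z$ is one of the unknowns, there is no Hodge theorem for these forms, and He \cite[Section 9.4]{He} asked how topology constrains their existence. It was expected that no metric on $S^3$ carries one. This is false: Chen and He \cite{CH} showed that every closed oriented 3-manifold has a metric with a nondegenerate $\ZT$ harmonic 1-form. The question that can have a topological answer is the following.

\begin{question}\label{question}
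Which closed manifolds carry a $\ZT$ harmonic 1-form for every Riemannian metric?
\end{question}

He, Wentworth and Zhang \cite{HWZ} proved that reducible and Haken 3-manifolds do, using harmonic maps to trees. Sun \cite{SunW} treated Seifert manifolds, and conjectured that every non-Haken hyperbolic rational homology sphere has a metric without such forms. In the direction of nonexistence, the basic tool has been the Bochner formula, which applies when the Ricci curvature is positive.

A group has \emph{property $\FR$} if each of its isometric actions on a complete $\R$-tree has a fixed point. Our main theorem answers Question \ref{question} in dimension at least five, and stably in dimension four.

\begin{theorem}\label{thm_main}
Let $M$ be a closed connected oriented manifold of dimension $n\geq4$.
\begin{itemize}
\item[(i)] If $\pi_1(M)$ does not have property $\FR$, then every metric on $M$ carries a $\ZT$ harmonic 1-form.
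\item[(ii)] If $\pi_1(M)$ has property $\FR$ and $n\geq5$, then there is a nonempty open set of metrics on $M$ that carry no $\ZT$ harmonic 1-form.
\item[(iii)] If $\pi_1(M)$ has property $\FR$ and $n=4$, then the conclusion of (ii) holds for $M\#k(S^2\times S^2)$ for all large $k$.
\end{itemize}
\end{theorem}

Part (i) is the argument of \cite{HWZ}, which does not depend on the dimension. Parts (ii) and (iii) are new. They apply when $\pi_1(M)$ is finite or has Kazhdan's property (T) \cite{HV}, and they need no curvature hypothesis. They also give a stable form of Sun's conjecture.

\begin{corollary}\label{cor_three}
A closed connected oriented 3-manifold $Y$ is irreducible and non-Haken if and only if $Y\times S^2$ has a metric without $\ZT$ harmonic 1-forms.
\end{corollary}

For special Lagrangians, we obtain a rigidity theorem which is complementary to the branched deformation theorem of \cite{He}.

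\begin{theorem}\label{thm_rigid}
Let $(X,J,\omega,\Omega)$ be a Calabi-Yau $n$-fold with $n\geq5$, and let $L$ be a closed connected embedded special Lagrangian such that $\pi_1(L)$ has property $\FR$. Then there are a K\"ahler form $\omega'\in[\omega]$ and a tubular neighborhood $U$ of $L$ such that
\begin{itemize}
\item[(i)] $L$ is special Lagrangian for $(\omega',\Omega)$,
\item[(ii)] $2L$ is the only special Lagrangian integral cycle for $(\omega',\Omega)$ that is supported in $U$ and homologous to $2L$ in $U$.
\end{itemize}
\end{theorem}

The form $\omega'$ need not be Ricci-flat. Earlier results of this kind assume positive Ricci curvature on $L$ \cite{TW}, or assume that the competitors are immersed and have unobstructed Floer cohomology \cite{AI}.

The proof of Theorem \ref{thm_main} has to overcome two difficulties. The first is that a $\ZT$ harmonic 1-form need not come from a tree, as the examples on $S^3$ show. We choose a metric for which every solution is close to a quadratic differential $q$ on a surface $S\subset M$. We then span finitely many loops of $S$ by discs, each of which imposes an inequality on $q$. For a suitable $S$, these inequalities force an action of $\pi_1(M)$ on a tree.

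The second difficulty is that the branch locus could fold the solution in the thin regions where the discs meet $S$, which would destroy the inequalities. We exclude this with integral identities that hold for all two-valued Sobolev forms, so the branch locus never has to be located.

The freedom to change the metric in order to control harmonic forms goes back to Calabi \cite{Cal}, and is used in \cite{CHY} to construct $\ZT$ harmonic 1-forms. Our weights are those of Witten \cite{Wit}. Legal turns come from the theory of train tracks \cite{BH}, and our tautness condition is modeled on a hypothesis in \cite[Theorem 1.7]{HWZ}. The discs must be disjointly embedded, and this is the source of the restriction on $n$. We do not settle Question \ref{question} in dimension three, or in dimension four without stabilization.

Section \ref{sec_analytic} develops the analytic theory of two-valued forms. Section \ref{sec_surface} constructs the surface $S$. Sections \ref{sec_outside} and \ref{sec_near} construct the metric away from $S$ and near $S$. Section \ref{sec_app} contains the applications.

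\textbf{Conventions.} We write $a\LS b$ or $a=O(b)$ when $|a|\leq Cb$ with $C$ independent of the parameter that is being sent to infinity. We pass to subsequences without changing notation. The ball of radius $r$ in $\R^{n-2}$ is $B_r$, and $D$ is the unit disc in $\R^2=\mathbb C$.

\section{Two-Valued Harmonic 1-Forms and the Analytic Theory}\label{sec_analytic}

In this section, we enlarge the class of $\ZT$ harmonic 1-forms to one that is closed under weak limits, and we record its integral identities.

\subsection{Two-valued Sobolev sections}
Let $E$ be a Euclidean vector bundle. The map $\Theta(v)=v\otimes v/|v|$, with $\Theta(0)=0$, is bi-Lipschitz from $E/\{\pm1\}$ onto a closed cone in $\mathrm{Sym}^2E$. It is a local diffeomorphism onto its image away from the zero section.

A two-valued section $\pm v$ is in $W^{1,2}$ if $V=\Theta(v)$ is. Then $\na v$ is defined almost everywhere, up to the same sign as $v$, by $\na V=d\Theta_v(\na v)$ on $\{v\neq0\}$ and $\na v=0$ on $\{v=0\}$. This is the symmetric case of Almgren's two-valued Sobolev maps \cite{DS1}. Even Lipschitz functions of $v$ are ordinary $W^{1,2}$ functions, and traces and convergence are defined through $V$.

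In a local trivialization we can write
\begin{equation}\label{eq_AdV}
v_a\,dv_b=\sum_\gamma A_{ab}^\gamma(V)\,dV_\gamma,
\end{equation}
with coefficients that are Lipschitz and homogeneous of degree one. This has two consequences. First, $d(v_a\,dv_b)=dv_a\wedge dv_b$ in the sense of distributions. Second, a sequence bounded in $W^{1,2}$ has a subsequence converging in $L^2$, along which the products $v_a\,dv_b$ converge as distributions.

\begin{definition}
Let $W$ be a smooth positive function on $(M,g)$. A \emph{two-valued harmonic form} for $(g,W)$ is a two-valued 1-form $\pm v\in W^{1,2}$ with $dv=0$ and $\dv(Wv)=0$ almost everywhere.
\end{definition}

These equations pass to limits of sequences bounded in $W^{1,2}$. They are the same for $(g,W)$ and for $(W^{2/(n-2)}g,1)$. A $\ZT$ harmonic 1-form $\alpha$ is a two-valued harmonic form for $(g,1)$, as one sees by cutting off $\Theta(\alpha)$ where $|\alpha|\leq\epsilon$ and letting $\epsilon\to0$.

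\subsection{Integral identities}

\begin{lemma}\label{lem_jac}
Let $N$ be a compact oriented $n$-manifold with boundary. Let $\pm(\psi,\beta)$ be a two-valued $W^{1,2}$ pair consisting of a function and an $(n-2)$-form. Suppose that the trace of $|\psi|$ equals a constant $c\geq0$ near $\pa N\cap\operatorname{supp}\beta$. Then $\int_Nd\psi\wedge d\beta=0$.
\end{lemma}
\begin{proof}
By a partition of unity, we may assume that $\beta=b\eta$, where $\eta$ has constant coefficients in a chart and $b$ has compact support there. By truncating and passing to the limit, we may assume that $\psi$ and $b$ are bounded. Since $d\psi=0$ almost everywhere on $\{|\psi|=c\}$, we may also replace $\psi$ by $\phi(\psi)$, where $\phi$ is odd, Lipschitz, and locally constant near $\pm c$.

Choose an even smooth function $\theta$ that vanishes at $\pm c$ and equals $1$ on the support of $\phi'$. Then $b\,d\phi(\psi)=\theta(\psi)\,b\,d\phi(\psi)$. By \eqref{eq_AdV}, this is a sum of terms $h\,dk$, where $h,k\in W^{1,2}$ are single-valued and $h$ has compact support in the chart and zero trace. Each such term satisfies $\int dh\wedge dk\wedge\eta=0$.
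\end{proof}

\begin{lemma}\label{lem_id}
Let $\pm v$ be a two-valued harmonic form for $(g,W)$, with $W=e^{-f}$, and write $\Delta_f=W^{-1}\dv(W\na\,\cdot\,)$.
\begin{itemize}
\item[(i)] For a vector field $X$ and the inward unit normal $\nu$,
$$\int\Big(\lan\na_vX,v\ran-\tfrac12|v|^2\dv X+\tfrac12X(f)|v|^2\Big)W=\int_{\pa}\Big(\tfrac12|v|^2\lan X,\nu\ran-v(X)v(\nu)\Big)W.$$
\item[(ii)] In the interior, $\frac12\Delta_f|v|^2=|\na v|^2+(\Ric+\Hess f)(v,v)$ as distributions.
\item[(iii)] On a Riemannian product with a Euclidean factor $y$, with $f=\tau|y|^2/2$, the component $v_y$ along that factor satisfies $\frac12\Delta_f|v_y|^2=|\na v_y|^2+\tau|v_y|^2$.
\end{itemize}
Moreover, any closed two-valued $W^{1,2}$ form $\pm w$ on a closed manifold satisfies
\begin{equation}\label{eq_slice}
\int|\na w|^2=\int(\dv w)^2-\int\Ric(w,w).
\end{equation}
\end{lemma}
\begin{proof}
For (i), apply the divergence theorem to the single-valued $W^{1,1}$ vector field $W(v(X)v-\frac12|v|^2X)$. For the rest, use
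$$\dv\big(\na_XY-(\dv Y)X\big)=\operatorname{tr}(\na X\circ\na Y)-\dv X\dv Y+\Ric(X,Y).$$
Second derivatives enter its proof only through $d(v_a\,dv_b)=dv_a\wedge dv_b$, so it holds for two-valued $W^{1,2}$ pairs $\pm(X,Y)$. Take $(X,Y)=(v,v)$, $(v_y,v)$ and $(w,w)$, and use the symmetry of $\na v$ and $\na w$.
\end{proof}

On a surface with $W=1$, identity (i) for all compactly supported $X$ says that $q=(2v^{1,0})^2$ is weakly holomorphic. Thus $v=\pm\rq$ for a holomorphic quadratic differential $q$.

By (ii), the $L^2$ norm of a solution on a closed manifold bounds its $W^{1,2}$ norm. Hence \emph{the set of metrics with no nonzero two-valued harmonic form is open}.

\subsection{The forms that come from trees}

\begin{proof}[Proof of Theorem \ref{thm_main} (i)]
We follow \cite{HWZ}. Let $\pi_1(M)$ act on a complete $\R$-tree without a fixed point. If it fixes an end, the translation length along that end is a nonzero homomorphism to $\R$, and we take an ordinary harmonic form. Otherwise there is a nonconstant equivariant harmonic map $u$ from the universal cover to the tree \cite{KS}.

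By \cite{GS,SunX}, the order of $u$ at a point is either $1$ or at least $1+\epsilon$, for a fixed $\epsilon>0$. Near a point of order one, $u$ maps into a geodesic and is a harmonic function with $du\neq0$. Let $Z$ be the set of the remaining points. The monotonicity formula and the Lipschitz estimate give $|du|\LS\operatorname{dist}(\cdot,Z)^\epsilon$. So $\alpha=\pm du$ is harmonic on $M\setminus Z$, and $|\alpha|$ extends by zero to a H\"older continuous function.

Finally, let $G$ be smooth and convex, with $G=0$ near $0$, $G'\leq1$, and $G'=1$ on $[\delta,\infty)$. The Bochner formula gives $\Delta G(|\alpha|^2)\geq G'(|\alpha|^2)(2|\na\alpha|^2-C|\alpha|^2)$. Integrating and letting $\delta\to0$ shows that $\na\alpha\in L^2$.
\end{proof}

\section{Quadratic Differentials and the Fixed Point Property}\label{sec_surface}

In this section, $\Gamma$ is a finitely generated group with property $\FR$. We turn this property into finitely many inequalities for the quadratic differentials on one Riemann surface.

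\subsection{Fluxes on graphs}
A \emph{marked graph} is a finite connected trivalent graph $G$, with a length $\ell_e>0$ for each edge and a surjection $\phi:\pi_1(G)\to\Gamma$. We write $\tilde G$ for the corresponding covering with group $\Gamma$. A \emph{flux} is a collection of numbers $x_e\geq0$, one for each edge.

If $e,e',e''$ are the three half-edges at a vertex, the turn between $e$ and $e'$ is \emph{legal} if
$$x_e>0,\qquad x_{e'}>0,\qquad x_{e''}<x_e+x_{e'}.$$
An edge path without backtracking is legal if its edges have positive flux and all its turns are legal.

\begin{definition}
A flux is \emph{taut} if
\begin{itemize}
\item[(a)] the three fluxes at each vertex satisfy the triangle inequalities,
\item[(b)] every legal path in $\tilde G$ is a shortest path between its endpoints when each edge $e$ is given the length $\ell_ex_e$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop_graph}
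There is a marked graph with no nonzero taut flux.
\end{proposition}
\begin{proof}
Start with any marked graph $G_0$ with edges of length one. Let $P\subset\tilde G_0$ be the set of rational interior points of edges, and enumerate $P\times P$ as $(p_i,p_i')$.

For each $k$, we form $G_k$ by adding $k$ new edges to $G_0$. The marking is extended so that the $i$-th new edge has a lift joining a point within $1/k$ of $p_i$ to a point within $1/k$ of $p_i'$. The $2k$ feet are chosen to be distinct interior points of edges of $G_0$. The pieces of the old edges keep their lengths, and the new edges get the length $k^2\max_{i\leq k}(\operatorname{dist}(p_i,p'_i)+2)$. Suppose that every $G_k$ has a nonzero taut flux.

$\bullet$ \textbf{Step 1:} the limit space. Apply (b) to a path consisting of one new edge. This shows that its flux is at most $k^{-2}$ times the largest flux on an old edge. Normalize the latter to be $1$. By (a), the flux varies by at most $2/k$ along each edge of $G_0$. So the fluxes converge to a nonzero flux $x$ on $G_0$ that satisfies (a).

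Restrict the path pseudometric of $\tilde G_k$, with edge lengths $\ell_ex_e$, to $\tilde G_0$. It is bounded by the original metric of $\tilde G_0$, so it converges locally uniformly to a $\Gamma$-invariant pseudometric $d$. Let $\mathcal T$ be the associated metric space.

Edges with $x_e=0$ collapse to points of $\mathcal T$. If $x_e>0$ and $k$ is large, then going straight along $e$ past a foot is legal in $G_k$. Legal turns of $x$ are also legal in $G_k$ for large $k$. By (b), every legal path of $x$ therefore maps to a geodesic of $\mathcal T$, of length $\sum x_e$.

A legal path can always be continued, by turning into whichever of the other two half-edges has the larger flux. So $\mathcal T$ is unbounded. Since $G_0$ is compact, the orbits of $\Gamma$ are unbounded.

$\bullet$ \textbf{Step 2:} projection to an edge. Fix an edge $e$ of $\tilde G_0$ with $x_e>0$, and identify its image in $\mathcal T$ with $[0,x_e]$. We claim that there is a continuous map $\pi:\mathcal T\to[0,x_e]$ such that
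\begin{align}
d(y,t)&=d(y,\pi y)+|t-\pi y| &&\text{for } t\in[0,x_e],\label{eq_gate1}\\
d(y,z)&=d(y,\pi y)+|\pi y-\pi z|+d(\pi z,z)&&\text{if }\pi y\neq\pi z.\label{eq_gate2}
\end{align}

Let $t\in P\cap e$ and $y\in P$, with $d(t,y)>0$. For large $k$, the new edge joining points near $t$ and $y$ has positive length, and hence positive flux. Consider its foot near $t$. The turn from the new edge into the side of $e$ with the larger flux is legal. After taking a diagonal subsequence, this side does not depend on $k$. We say that $y$ is \emph{behind} $t$ if it is the side of $x_e$, and \emph{ahead of} $t$ if it is the side of $0$.

By (b), the function $d(y,\cdot)$ has slope $1$ on $[t,x_e]$ in the first case, and slope $-1$ on $[0,t]$ in the second. One of these holds for a dense set of $t$. This gives \eqref{eq_gate1} for a unique point $\pi y$. It also shows that $y$ is behind each such $t>\pi y$ and ahead of each such $t<\pi y$.

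Now let $y,z\in P$, and take $t,t'\in P$ with $\pi y<t<t'<\pi z$. In $\tilde G_k$, follow the new edge from $y$ to $t$, then $e$ from $t$ to $t'$, and then the new edge from $t'$ to $z$. This path is legal. By (b), $d(y,z)=d(y,t)+t'-t+d(t',z)$, which is \eqref{eq_gate2}. Since $2\pi y=d(y,0)-d(y,x_e)+x_e$, the map $\pi$ and both identities extend to $\mathcal T$ by continuity.

$\bullet$ \textbf{Step 3:} $\mathcal T$ is a tree. We build $\mathcal T$ by adding one segment at a time, each meeting the union $Y$ of the previous ones. Assume inductively that $(Y,d)$ is a finite metric tree. Let $e$ be the next segment, and let $J=\pi(Y)$, which is a closed interval.

We show that $J\subset Y$. If $J$ is a point, it is the point where $e$ meets $Y$. Otherwise, take $y,z\in Y$ and $t$ with $\pi y<t<\pi z$. The geodesic from $y$ to $z$ in $Y$ contains a point $w$ with $\pi w=t$. Substituting \eqref{eq_gate2} into $d(y,z)=d(y,w)+d(w,z)$ gives $d(w,t)=0$. So $J\subset Y$.

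By \eqref{eq_gate1}, $Y\cup e$ is $Y$ with at most two segments attached at the endpoints of $J$, and is again a metric tree. Thus $\mathcal T$ is an $\R$-tree on which $\Gamma$ has unbounded orbits. The action on its completion has no fixed point, which contradicts property $\FR$.
\end{proof}

\subsection{Taut quadratic differentials}
For a holomorphic quadratic differential $q$ and a path $\gamma$, write $|\gamma|_q=\int_\gamma|\rq|$. A \emph{transversal} is a smooth path with $\rq(\dot\gamma)\neq0$ everywhere. We recall a classical fact \cite[Section 24]{Str}. It holds because, in a disc, each regular leaf of $\ker\rq$ separates and meets a transversal at most once.

\begin{lemma}\label{lem_disc}
Let $q$ be holomorphic on a disc, and let $\sigma$ be a transversal. Then $|\sigma|_q\leq|\gamma|_q$ for every path $\gamma$ with the same endpoints.
\end{lemma}

Given a closed Riemann surface $S$ and a homomorphism $\phi:\pi_1(S)\to\Gamma$, we call $q$ \emph{taut} if $|\sigma|_q\leq|\gamma|_q$ whenever $\sigma$ is a transversal and $\gamma$ is a path with the same endpoints and $\phi(\sigma\gamma^{-1})=1$.

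\begin{proposition}\label{prop_surface}
There are a closed Riemann surface $S$, bounding a handlebody $\mathcal H$, and a surjection $\phi:\pi_1(S)\to\pi_1(\mathcal H)\to\Gamma$ for which no nonzero holomorphic quadratic differential is taut.
\end{proposition}
\begin{proof}
Let $G$ be as in Proposition \ref{prop_graph}. For each vertex, take a copy of $\mathbb{CP}^1\setminus\{0,1,\infty\}$, with the local coordinates $z$, $1-z$, $1/z$ at the punctures. Remove small discs about the punctures, and call what remains a core. For each edge $e$, join the corresponding boundary circles by a flat cylinder of circumference $2\pi$ and length $\ell_eR$. Its coordinate $\xi$ agrees with minus the logarithm of the local coordinate at each end, up to sign and translation.

The result $S_R$ bounds a handlebody with spine $G$, which defines $\phi$. Loops contained in a core have trivial image. Suppose that $q_R$ is nonzero and taut for a sequence $R\to\infty$. Normalize its supremum over the cores to be $1$.

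On the cylinder of $e$, the function $q_R/d\xi^2$ is bounded by the maximum principle. So it differs from its mean $c_{e,R}$ by $O(e^{-s})$, where $s$ is the distance to the ends. Thus $c_{e,R}\to c_e$, and $q_R$ converges on each punctured sphere to a differential with at most double poles, whose leading coefficients are the $c_e$. These coefficients determine the limit, so they are not all zero.

If $c_e\notin[0,\infty)$, the middle circle of the cylinder is a closed transversal with trivial image in $\Gamma$, and this violates tautness. So $c_e=x_e^2$ with $x_e\geq0$. We will show that the flux $x$ is taut, which is a contradiction.

At a vertex with fluxes $x_1,x_2,x_3$ at $0,1,\infty$, the limit is
$$q=\frac{Q(z)\,dz^2}{z^2(1-z)^2},\qquad Q(z)=\big(x_1(1-z)-x_2z\big)^2+\big((x_1+x_2)^2-x_3^2\big)z(1-z).$$

Suppose that $x_3>x_1+x_2$. Then $Q<0$ on a subinterval of $(0,1)$. Let $\sigma$ be the trajectory with $q(\dot\sigma,\dot\sigma)=1$ through a generic point $\sigma(0)$ of this subinterval. It avoids the zeros and simple poles, so it is defined for all time. It crosses the real axis orthogonally, so $\sigma(-t)=\overline{\sigma(t)}$.

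Any point can be joined to its conjugate by a path $\gamma$ with $|\gamma|_q\leq C$; near a puncture, use an arc of a small circle. On the other hand, the transversal $\sigma|_{[-t,t]}$ has $|\cdot|_q$ equal to $2t$. For large $t$ this is a strict violation of tautness, and it persists for $q_R$. This proves (a).

If the turn from $1$ to $2$ is legal, then $Q>0$ on $[0,1]$, so the interval $(0,1)$ is a transversal joining the two punctures. A legal edge path therefore lifts to a transversal of $q_R$ for large $R$. It follows such intervals in the cores, and runs along the cylinders, turning slowly through an angle of at most $\pi$ in the middle of each. Its measure $|\cdot|_{q_R}$ is $R\sum\ell_ex_e+o(R)$.

Any other edge path with the same endpoints in $\tilde G$ lifts to a competitor whose measure is given by the same formula. Dividing by $R$ and using the tautness of $q_R$ proves (b).
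\end{proof}

\begin{corollary}\label{cor_tests}
For $(S,\phi)$ as above, there are finitely many smooth loops $c_j:\pa D\to S$ with $\phi(c_j)=1$, and closed arcs $\sigma_j\subset\pa D$, with the following property. For each $q\neq0$ there is $j$ such that the function $a=|\rq(\dot c_j)|$ satisfies
\begin{equation}\label{eq_violate}
a>0\ \text{ on }\sigma_j,\qquad\int_{\sigma_j}a>\int_{\pa D\setminus\sigma_j}a.
\end{equation}
This property is preserved by $\mathcal C^1$ small perturbations of the loops.
\end{corollary}
\begin{proof}
Each $q\neq0$ fails to be taut. Shortening the transversal slightly and smoothing the corners gives a loop satisfying \eqref{eq_violate}. The condition is open in $q$ and in the loop, and the unit sphere of quadratic differentials is compact.
\end{proof}

\section{Construction of the Metric Away from the Surface}\label{sec_outside}

From now on, $\Gamma=\pi_1(M)$ has property $\FR$. In this section, we embed $S$ in $M$. We then find a metric on the complement of a tubular neighborhood for which no quadratic differential is the boundary value of a two-valued harmonic form.

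\subsection{The handle decomposition}

\begin{lemma}\label{lem_handles}
If $n\geq5$, there is an embedding $S\times\bar B_2\subset M$ inducing $\phi$, such that $N=M\setminus(S\times B_2)$ is obtained from $\pa N=S\times S^{n-3}$ as follows. First attach 2-handles along disjoint circles whose projections to $S$ are loops as in Corollary \ref{cor_tests}. Then attach handles of index at least two. If $n=4$, the same holds with $M$ replaced by $M\#k(S^2\times S^2)$, for all large $k$.
\end{lemma}
\begin{proof}
Embed the spine of $\mathcal H$ in $M$ so that it induces the given surjection. Since $M$ is oriented, a neighborhood of the spine is $\mathcal H\times\R^{n-3}$. This embeds $S$ with trivial normal bundle. Lift the $c_j$ to $\pa N$, and perturb them to be disjointly embedded. They are null-homotopic in $M$.

Let $n\geq5$. By general position, the circles bound disjoint embedded discs in $N$, which give the first 2-handles. The union of $S\times\bar B_2$ with these handles is a regular neighborhood of a 2-complex of codimension at least three, whose fundamental group surjects onto $\pi_1(M)$. So the rest of $M$ is 1-connected relative to its boundary. By Wall's theorem \cite{Wal}, a compact manifold of dimension at least five with this property has a handle decomposition without handles of index $0$ or $1$.

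Let $n=4$, and take a handle decomposition of $N$ without 0-handles. Given a circle in a level set which is null-homotopic in $M$, insert a 2-handle along it and a second 2-handle along its 0-framed meridian. This leaves the level set unchanged and performs a surgery on the circle. For a suitable framing, it replaces $M$ by $M\#(S^2\times S^2)$.

Since $\pi_1(\pa N)\to\pi_1(M)$ is onto, each 1-handle is traversed once by such a circle, which meets no other 1-handle. The inserted 2-handle then cancels the 1-handle. After all the 1-handles are removed, we do the same along the circles $c_j$, and along as many trivial circles as we like.
\end{proof}

\subsection{The weight}
Write the first 2-handles as $D_j\times B_3$, with coordinates $(x,y)$, attached along $\pa D_j\times B_3$. Here $D_j$ is a copy of $D$. Choose a metric $g$ on $N$ that is Euclidean on these handles. On a neighborhood of $\pa N$ and of the handles, choose a boundary defining function $\rho$ with $|\na\rho|=1$ on $\pa N$ and $\rho=(1-|x|^2)/2$ on the handles.

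Let $f_1(t)=t^2/2$ for $t\leq1$, with $f_1'>0$ on $(0,2)$ and $f_1$ constant for $t\geq2$. Let $f_2$ be nondecreasing, equal to $0$ for $t\leq1$ and to $1$ for $t\geq3/2$. Put
$$f=f_1(|y|)+f_2(|y|)\rho\ \text{ on the handles},\qquad f=f_1(2)+\rho\ \text{ elsewhere near }\pa N.$$
For small $\epsilon$, the set $\{f\leq f_1(2)+\epsilon\}$ is a collar of $\pa N$ with these 2-handles attached. The critical set of $f$ in it is $\bigcup_j D_j\times\{0\}$.

By Lemma \ref{lem_handles}, $f$ extends over $N$, with values above $f_1(2)+\epsilon$, so that all the other critical points are nondegenerate of index at least two. We take $g$ to be Euclidean in Morse coordinates near these points, so that $\Hess f$ has eigenvalues $\pm1$ there.

Note that $f=|y|^2/2$ on $D_j\times B_1$, and that $f\geq1/2$ outside these sets. Also, cutting off $\na\rho$ by a function of $\rho$ gives a vector field $Y$ with $Y=\nu$ on $\pa N$ and $Y(f)\geq0$.

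\subsection{The boundary value problem}
Let $\pi:\pa N\to S$ be the projection. A \emph{boundary solution} is a pair $(q,v)$, where $q$ is a holomorphic quadratic differential on $S$ and $\pm v$ is a two-valued harmonic form on $N$ whose tangential trace is $v^\top=\pm\pi^*\rq$.

\begin{proposition}\label{prop_outside}
For large $\tau$, the only boundary solution for $(g,e^{-\tau f})$ is zero.
\end{proposition}
\begin{proof}
Suppose that $(q_\tau,v_\tau)\neq0$ are boundary solutions with $\tau\to\infty$. We usually drop the index from $v_\tau$. Let $dm$ be $(\tau/2\pi)^{(n-2)/2}e^{-\tau f}$ times the Riemannian measure, on $N$ or on $\pa N$. On $D_j\times B_1$ it is $dx\,d\mu_\tau(y)$, where $\mu_\tau$ is a Gaussian probability measure. The total mass of $\pa N$ is bounded. Normalize
$$\|q_\tau\|+\int_N|v|^2dm=1,$$
and let $q_\tau\to q$. Then $\int_{\pa N}|v^\top|^2dm\LS\|q_\tau\|$.

$\bullet$ \textbf{Step 1:} the solution concentrates on the discs. Lemma \ref{lem_id} (i) with $X=Y$ gives $\int_{\pa N}v(\nu)^2dm\LS1$. With $X=\na f$, it then gives
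$$\tau\int_N|\na f|^2|v|^2dm\LS1.$$

Near a critical point of index $k\geq2$, we have $\Hess(\tau f)\geq-\tau$. The lowest eigenvalue of the harmonic oscillator gives $\int|\na h|^2dm\geq k\tau\int h^2dm$ for $h$ supported near the point. Test Lemma \ref{lem_id} (ii) with the square of a cutoff $\zeta$, and use Kato's inequality and $h=\zeta|v|$. We obtain
$$(k-1)\tau\int\zeta^2|v|^2dm\leq\int|\na\zeta|^2|v|^2dm.$$
Therefore the integral of $|v|^2dm$ outside any fixed neighborhood of $\bigcup_jD_j\times\{0\}$ tends to zero.

In the remaining steps, $\zeta(y)$ is a cutoff equal to $1$ near $0$, with small support in $B_1$. By Step 1, $\int|\na\zeta||v|^2dm\to0$ on each handle, and the same holds with $|\na\zeta|^2$. We write $\lan h\ran(x)=\int\zeta^2h\,d\mu_\tau(y)$.

$\bullet$ \textbf{Step 2:} $q\neq0$. On $D_j\times B_1$, take $X=-\zeta^2x$ in Lemma \ref{lem_id} (i). Since $X(f)=0$, we get
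$$\int_{\pa D_j}\lan|v^\top|^2-v(\nu)^2\ran=2\int_{D_j}\lan|v_y|^2\ran+o(1).$$
Hence $\int_{\pa D_j}\lan|v|^2\ran\LS\|q_\tau\|+o(1)$.

By Lemma \ref{lem_id} (ii), $\Delta_x\lan|v|^2\ran\geq-2\int|\na\zeta|^2|v|^2d\mu_\tau$, and the right side tends to zero in $L^1(D_j)$. Comparing means over circles gives $\int_{D_j}\lan|v|^2\ran\LS\|q_\tau\|+o(1)$. If $q=0$, this and Step 1 contradict the normalization.

So we can fix $j$ such that $a=|\rq(\dot c_j)|$ satisfies \eqref{eq_violate}. We write $D=D_j$ and $\sigma=\sigma_j$.

$\bullet$ \textbf{Step 3:} the limit on $D$. By Lemma \ref{lem_id} (ii), $\lan|\na v|^2+\tau|v_y|^2\ran$ is bounded in $L^1_{\rm loc}(D)$. Let $V=\Theta(v)$. The Gaussian Poincar\'e inequality in $y$ gives $\lan|V-\lan V\ran|^2\ran\to0$ in $L^1_{\rm loc}(D)$, and $\lan V\ran$ is bounded in $W^{1,2}_{\rm loc}(D)$. So $v$ converges in this sense to a two-valued 1-form $\pm v_\infty$ on $D$.

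Apply Lemma \ref{lem_id} (i) with $X=\zeta^2X_0(x)$, where $X_0$ has compact support in $D$. In the limit, this shows that $v_\infty=\pm\operatorname{Re}\sqrt{q_D}$, with $q_D$ holomorphic on $D$.

Let $K=\pa_\vartheta$ be the rotation field of $D$. Put $s=v(K)$ and $s_\infty=v_\infty(K)$. Then $\lan|s|\ran\to|s_\infty|$ in $L^1_{\rm loc}(D)$. On $\pa D\times B_1$, the trace of $|s|$ is $a_\tau=|\pi^*\operatorname{Re}\sqrt{q_\tau}(K)|$. These functions converge uniformly to a continuous function that equals $a$ at $y=0$.

Since $K$ preserves the metric and the weight, Cartan's formula gives
\begin{equation}\label{eq_cartan}
d\beta=e^{-\tau f}\star ds,\qquad\text{where }\beta=\iota_K(e^{-\tau f}\star v).
\end{equation}

$\bullet$ \textbf{Step 4:} an upper bound. Let $\bar a(x)$ be harmonic near $\bar D$, with $\bar a>a$ on $\pa D$. If the support of $\zeta$ is small and $\tau$ is large, then $\zeta^2h$ has zero trace, where $h=(|s|-\bar a)_+$.

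Apply Lemma \ref{lem_jac} to $\psi=\zeta^2h\operatorname{sign}s$ and to $\beta$, cut off outside the support of $\psi$. By \eqref{eq_cartan}, $\int\na(\zeta^2h)\cdot\na|s|\,dm=0$. The same identity holds with $\bar a$ in place of $|s|$, because $\bar a$ is harmonic and independent of $y$. Subtracting,
$$\int|\na(\zeta h)|^2dm=\int|\na\zeta|^2h^2dm\to0.$$
By the Poincar\'e inequality in $x$, we conclude that $|s_\infty|\leq\bar a$ on $D$.

$\bullet$ \textbf{Step 5:} the boundary values along $\sigma$. Near $\sigma\times\{0\}$, the functions $a_\tau$ are smooth and bounded below, with bounded derivatives. Extend them to be independent of $|x|$. Let $\eta(x)$ be a cutoff equal to $1$ near $\sigma$, such that $\eta\zeta$ is supported in this region.

The two-valued function $\psi=s/a_\tau$ satisfies $|\psi|=1$ on the boundary. Lemma \ref{lem_jac}, applied to $\psi$ and $\eta^2\zeta^2\beta$, gives
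$$\Big|\int\eta^2\zeta^2\,\na\psi\cdot\na s\,dm\Big|\LS\int\eta\zeta|\na\psi||v|\,dm.$$
Since $\na s=a_\tau\na\psi+\psi\na a_\tau$ and $|\psi|\LS|v|$, it follows that $\int\eta^2\zeta^2|\na s|^2dm\LS1$. So $\lan|s|\ran$ is bounded in $W^{1,2}$ near $\sigma$, up to the boundary. Hence $|s_\infty|\in W^{1,2}$ near $\sigma$, and its trace is $a$.

$\bullet$ \textbf{Step 6:} the contradiction. For $\vartheta\in\sigma$, put $e_r(\vartheta)=|s_\infty|(re^{i\vartheta})-a(\vartheta)$. By Step 5,
$$\|e_r\|^2_{L^2(\sigma)}=o(1-r),\qquad\liminf_{r\to1}\,(1-r)\|\pa_\vartheta e_r\|^2_{L^2(\sigma)}=0.$$
Since $\sup e_r^2\LS\|e_r\|^2+\|e_r\|\|\pa_\vartheta e_r\|$, we have $e_r\to0$ uniformly along a sequence $r\to1$.

For these radii, the arc $r\sigma$ is a transversal of $q_D$. By Lemma \ref{lem_disc} and Step 4,
$$\int_\sigma|s_\infty|(re^{i\vartheta})\,d\vartheta\leq\int_{\pa D\setminus\sigma}\bar a(re^{i\vartheta})\,d\vartheta.$$
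Let $r\to1$, and then let $\bar a$ tend to $a$ on $\pa D$. We get $\int_\sigma a\leq\int_{\pa D\setminus\sigma}a$, contrary to \eqref{eq_violate}.
\end{proof}

\section{Construction of the Metric Near the Surface}\label{sec_near}

In this section, we put a large weight on $S\times B_2$ and show that all solutions converge to boundary solutions. This will finish the proof of Theorem \ref{thm_main}.

\subsection{The family of weights}
Fix a metric $\hat g$ on $N$. On $S\times B_2$ put $r=|y|$. On a collar $\{2\leq r\leq2+\delta\}$ in $N$, put $r=2+\operatorname{dist}(\cdot,\pa N)$. Extend $\hat g$ over $M$ so that $\hat g=dr^2+g_r$ for $0<r\leq2+\delta$, and $\hat g=g_S+dy^2$ for $r\leq1$. Here $g_S$ is a metric in the conformal class of $S$.

Let $\theta$ be a nonincreasing smooth function, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For large $\Lambda$, define $F=F_\Lambda(r)$ by
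$$F'(r)=\Lambda r\,\theta(\Lambda(r-2)),\qquad F=0\ \text{ on }N.$$

\begin{proposition}\label{prop_near}
Suppose that $(\hat g,e^{-F_\Lambda})$ has a nonzero two-valued harmonic form on $M$ for a sequence $\Lambda\to\infty$. Then $(N,\hat g)$ has a nonzero boundary solution.
\end{proposition}

We normalize these forms by $\int_M|v|^2d\vol_{\hat g}=1$. All the norms below are unweighted.

\subsection{Estimates near $S$}
Test Lemma \ref{lem_id} (iii) with the square of a cutoff that equals $1$ on $\{r\leq3/4\}$ and is supported in $\{r<1\}$. Comparing the weight $e^{-\Lambda r^2/2}$ at $r=1/2$ and at $r=3/4$ gives
\begin{equation}\label{eq_core}
\int_{r\leq1/2}|\na v_y|^2+|v_y|^2\LS e^{-\Lambda/8}.
\end{equation}
Write $v=v_S+v_y$. The equations say that $\na_yv_S$ is the transpose of $\na_Sv_y$, and that $\dv_Sv_S=\Lambda y\cdot v_y-\dv_yv_y$. So both tend to zero in $L^2(\{r\leq1/2\})$.

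By \eqref{eq_slice} on the surfaces $S\times\{y\}$, the form $v$ is bounded in $W^{1,2}(\{r\leq1/2\})$. Its limit there is the pull-back of a two-valued harmonic form on $S$. Hence the limit is $\pm\rq$ for a holomorphic quadratic differential $q$.

\subsection{Estimates on the shell}
For $1/4\leq r\leq2+\delta$, write $v=w+h\,dr$, with $w$ tangent to the level sets of $r$. Let $d^\top$ and $\na^\top$ be the derivatives along the level sets, and let $m$ be the divergence of $w$ on a level set. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and product on a level set, regarded as functions of $r$.

With $H=\pa_r\log\vol_{g_r}$, the equations give
$$\pa_rw=d^\top h,\qquad\pa_rh=(F'-H)h-m.$$
By \eqref{eq_slice}, $\|\na^\top w\|\LS\|m\|+\|w\|$. We also have
\begin{equation}\label{eq_ode}
(\|h\|^2)'=2F'\|h\|^2-2(h,m)+O(\|h\|^2),\qquad(\|w\|^2)'=-2(h,m)+O(\|w\|^2).
\end{equation}

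Let $\chi(r)\geq0$ have compact support in $(1/4,2+\delta)$. Apply Lemma \ref{lem_jac} to $\psi=\chi h$ and $\beta=\iota_{w^\sharp}\vol_{g_r}$. Here
$$d\beta=m\,\vol_{g_r}+dr\wedge\iota_{(d^\top h+Bw)^\sharp}\vol_{g_r},$$
for a smooth endomorphism field $B$ that does not depend on $\Lambda$. We obtain
$$\int\chi\big(\|d^\top h\|^2+(d^\top h,Bw)-(m,\pa_rh)\big)dr=\int\chi'(h,m)\,dr.$$
Now integrate the second term by parts on each level set, and substitute for $\pa_rh$. This gives
\begin{equation}\label{eq_J}
\int\chi\big(\|d^\top h\|^2+\|m\|^2\big)=\int(\chi'+F'\chi)(h,m)+O\Big(\int\chi\|h\|(\|m\|+\|w\|)\Big).
\end{equation}

We now choose $\chi$. For a constant $\lambda$ to be fixed below, put
$$\mu=\frac1{1+\Lambda e^F},\qquad\kappa=F'\mu,\qquad\chi_1=\Lambda\mu e^{-\lambda r},\qquad\chi=\zeta^2\chi_1,\qquad m_1=m-\kappa h,$$
where $\zeta(r)$ is a cutoff equal to $1$ on $[1/3,2+\delta/2]$. For fixed $\lambda$, these functions have the following properties.
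\begin{itemize}
\item Everywhere, $\chi_1\gtrsim1$ and $0\leq\kappa\LS\chi_1$.
\item For $r\leq2-1/\Lambda$, we have $\chi_1\LS\kappa$ and $F''>0$.
\item For $r\geq2-1/\Lambda$, we have $\chi_1\LS1$ and $\mu\LS1/\Lambda$.
\item On compact subsets of $\{r<2\}$, we have $\chi_1\to\infty$.
\end{itemize}

\begin{lemma}\label{lem_shell}
For a suitable fixed $\lambda$ and all large $\Lambda$,
$$\int\chi\big(\|d^\top h\|^2+\|m_1\|^2+\kappa\|h\|^2\big)dr+\sup_{1/3\leq r\leq2}\|h\|^2\LS1.$$
\end{lemma}
\begin{proof}
Since $\mu'=-F'\mu(1-\mu)$, we have
$$\chi_1'+F'\chi_1=(\kappa-\lambda)\chi_1,\qquad(\chi_1\kappa)'=\chi_1\big(F''\mu-\lambda\kappa-2\kappa(F'-\kappa)\big).$$
Moreover,
$$\|m\|^2-(\kappa-\lambda)(h,m)=\|m_1\|^2+(\kappa+\lambda)(h,m_1)+\lambda\kappa\|h\|^2,$$
and by \eqref{eq_ode},
$$(h,m_1)=(F'-\kappa)\|h\|^2-\tfrac12(\|h\|^2)'+O(\|h\|^2).$$
Insert these into \eqref{eq_J}, using the last formula in the term $\kappa(h,m_1)$, and integrate by parts in $r$. The terms containing $\kappa(F'-\kappa)$ cancel, and we are left with
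\begin{multline*}
\int\chi\Big(\|d^\top h\|^2+\|m_1\|^2+\lambda(h,m_1)+\tfrac12(\lambda\kappa+F''\mu)\|h\|^2\Big)\\
=\int(\zeta^2)'\chi_1\Big((h,m)-\tfrac12\kappa\|h\|^2\Big)+O\Big(\int\chi\big(\kappa\|h\|^2+\|h\|\|m_1\|+\|h\|\|w\|\big)\Big).
\end{multline*}
The implied constant does not depend on $\lambda$. Fix $\lambda$ large enough to absorb the term $\chi\kappa\|h\|^2$ on the right.

The terms containing $\|h\|\|m_1\|$ are absorbed at the cost of a multiple of $\chi\|h\|^2$. By the properties listed above, for any $\epsilon>0$,
$$\chi\big(\|h\|^2+\|h\|\|w\|\big)\leq\epsilon\chi\kappa\|h\|^2+C_\epsilon\big(\|h\|^2+\|w\|^2\big),$$
and the last term has bounded integral.

The cutoff term is exponentially small on $[1/4,1/3]$, by \eqref{eq_core}. On $[2+\delta/2,2+\delta]$ we have $\kappa=0$ and $m=m_1$, so there it is at most $\epsilon\int\chi\|m_1\|^2+C_\epsilon$. Finally, $F''\mu\geq0$ outside the interval $[2-1/\Lambda,2]$, and $F''\mu\geq-C\Lambda$ on it.

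Let $I$ denote the integral in the statement, which is finite because $v\in W^{1,2}$. We have shown that
$$I\LS1+\sup_{1/3\leq r\leq2}\|h\|^2.$$
By \eqref{eq_ode}, $(\|w\|^2-\|h\|^2)'\leq C(\|w\|^2+\|h\|^2)$. Integrate this from $r$ to $r'$, and average over $r'\in[2,2+\delta]$. This gives $\|h\|^2\leq\|w\|^2+C$ for $r\leq2$. Since $\pa_rw=d^\top h$, the trace inequality gives $\|w\|^2\leq\epsilon I+C_\epsilon$ on $[1/3,2]$. Taking $\epsilon$ small proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_near}]
We have $\|m\|^2\LS\|m_1\|^2+\chi_1\kappa\|h\|^2$. So Lemma \ref{lem_shell} bounds $\pa_rw$ and $\na^\top w$ in $L^2$, and $w$ is bounded in $W^{1,2}(\{1/3\leq r\leq2+\delta/2\})$.

On $\{2\leq r\leq2+\delta/2\}$, the lemma also bounds $d^\top h$ and $\pa_rh=-Hh-m$. Together with Lemma \ref{lem_id} (ii) in the interior of $N$, this shows that $v$ is bounded in $W^{1,2}(N)$.

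On compact subsets of $\{1/3\leq r<2\}$, both $\chi$ and $\kappa$ tend to infinity. So $\pa_rw$ and $h$ tend to zero in $L^2$ there. Since $\|h\|$ is bounded, $h\to0$ in $L^2(\{1/3\leq r\leq2\})$.

It follows that $v$ converges in $L^2(M)$ to a limit of norm one. For $1/3<r<2$, the limit is tangential and independent of $r$. Comparing with the region $\{r\leq1/2\}$, we see that it is the pull-back of $\pm\rq$ on all of $S\times B_2$. The tangential part of the limit is in $W^{1,2}$ across $\pa N$. Hence $q$ and the restriction of the limit to $N$ form a nonzero boundary solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main} (ii) and (iii)]
Take $N$ from Lemma \ref{lem_handles} and $\tau$ from Proposition \ref{prop_outside}. Put $\hat g=e^{-2\tau f/(n-2)}g$ on $N$. Then $(N,\hat g)$ has no nonzero boundary solution. By Proposition \ref{prop_near}, for large $\Lambda$ the smooth metric $e^{-2F_\Lambda/(n-2)}\hat g$ has no nonzero two-valued harmonic form. This condition is open, and it excludes $\ZT$ harmonic 1-forms.
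\end{proof}

\section{Applications}\label{sec_app}

\subsection{Three-manifolds and four-manifolds}
By Morgan and Shalen \cite{MS}, the fundamental group of a closed oriented 3-manifold has property $\FR$ if and only if the manifold is irreducible and non-Haken. Corollary \ref{cor_three} follows by applying Theorem \ref{thm_main} to $Y\times S^2$.

Taubes \cite{Tau2} proved that a sequence of Kapustin-Witten solutions whose Higgs fields are unbounded in $L^2$ produces a $\ZT$ harmonic 1-form. So Theorem \ref{thm_main} (iii) has the following consequence.

\begin{corollary}
Let $M$ be a closed oriented 4-manifold such that $\pi_1(M)$ has property $\FR$. For large $k$, there is a nonempty open set of metrics on $M\#k(S^2\times S^2)$ with the following property. For each $\mathrm{SU}(2)$ bundle and each value of the parameter, the Higgs fields of all solutions to the Kapustin-Witten equations are uniformly bounded in $L^2$.
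\end{corollary}

\subsection{Rigidity of special Lagrangians in multiplicity two}
For a K\"ahler form that need not be Ricci-flat, let $W$ be the norm of $\Omega$, normalized so that $\Omega|_L=W\vol_L$. Special Lagrangians are calibrated by $\operatorname{Re}\Omega$ for the metric $W^{2/n}g$. In a Weinstein neighborhood, the graph of a 1-form $\alpha$ is special Lagrangian if and only if
\begin{equation}\label{eq_SL}
d\alpha=0,\qquad\dv(W\alpha)=Q(\alpha,\na\alpha),
\end{equation}
where $Q=O(|\alpha|^2+|\na\alpha|^2)$ for small $\alpha$ and $\na\alpha$; see \cite{Joy,He}.

\begin{proposition}\label{prop_rigid}
Suppose that $(L,g_L,W)$ has no nonzero two-valued harmonic form. Then $L$ has a tubular neighborhood in which $2L$ is the only special Lagrangian integral cycle homologous to $2L$.
\end{proposition}
\begin{proof}
Otherwise there are such cycles $T_i\neq2L$ whose supports converge to $L$. They have the same mass as $2L$. Let $d$ be the distance to $L$ in the metric $W^{2/n}g$, and put $H_i=\int d^2\,d\|T_i\|$. By the constancy theorem, $H_i>0$.

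For an $n$-plane $P$ near $L$, let $\vartheta$ be the norm of the projection of $P$ to the normal directions of $L$. Since $L$ is minimal,
$$\operatorname{tr}_P\Hess(d^2/2)\geq\tfrac12\vartheta^2-Cd^2.$$
Each $T_i$ is stationary. So the first variation formula and the mean value inequality \cite{Sim} give
$$\int\vartheta^2d\|T_i\|+\sup_{\operatorname{supp}T_i}d^2\LS H_i.$$
A calibrated plane with small $\vartheta$ projects to $L$ with the positive orientation. Hence, in local trivializations of $T^*L$, the cylindrical excess of $T_i$ is $O(H_i)$.

Apply the Lipschitz approximation theorem for integral currents \cite[Proposition 2.2]{DS2}, with threshold $H_i^{1/2}$. In each chart we obtain an unordered pair $\{\alpha_i^1,\alpha_i^2\}$ of 1-forms with Lipschitz constant $O(H_i^{1/4})$, supremum $O(H_i^{1/2})$ and Dirichlet energy $O(H_i)$. Its graph coincides with $T_i$ outside a set of measure $O(H_i^{1/2})$, and the mass of $T_i$ over this set tends to zero.

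After division by $H_i^{1/2}$, the averages and the differences of these pairs are bounded in $W^{1,2}\cap L^\infty$. Their limits agree on the overlaps of the charts. They are not both zero, because the exceptional sets contribute only $o(H_i)$ to $H_i$.

Outside the exceptional sets, each sheet satisfies \eqref{eq_SL}. So the limit of the averages is a harmonic form for $(g_L,W)$, and the limit of the differences is a two-valued harmonic form. By hypothesis both vanish, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rigid}]
The proof of Theorem \ref{thm_main} (ii) gives a metric $g_*$ on $L$ with no nonzero two-valued harmonic form. Put $g'=c\,(\Omega|_L/\vol_{g_*})\,g_*$, with the constant $c$ so large that $g'>g_L$. With $W'=\Omega|_L/\vol_{g'}$, the harmonic equations for $(g',W')$ are those for $(g_*,1)$. By Proposition \ref{prop_rigid}, it suffices to find $\omega'\in[\omega]$ for which $L$ is Lagrangian with induced metric $g'$.

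Choose a function $u\geq0$ near $L$, vanishing to second order along $L$, whose Hessian on $JTL$ is such that $dd^cu$ induces $g'-g_L$ on $L$. Then $dd^cu$ is positive near $L$ and vanishes on $TL$. Also, $|du|^2\LS u$.

Choose $G$ with $G(t)=t$ near $0$, constant for large $t$, and satisfying $0\leq G'\leq1$ and $|tG''|\leq\eta$. This is possible for every $\eta>0$. For small $\eta$, and then small $\epsilon$, the form
$$\omega'=\omega+dd^c\big(\epsilon\,G(u/\epsilon)\big)$$
is K\"ahler and has the required properties.
\end{proof}

\end{document}
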